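\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{construction}{Lower Bound Construction}
\newtheorem{algo}{Algorithm}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\wn}[2]{\|#1\|_{[#2]}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\title{Randomization in Simplex-based Matrix Games:\\
Stronger Lower Bounds and a Polynomial Speedup}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study matrix games $\max_{\|w\|_p\le1}\min_{y\in\Delta}y^\top Aw$ in which $A$ is accessed through matrix-vector products from both sides. Kornowski and Shamir proved that deterministic algorithms need $\tilde\Omega(\epsilon^{-2/3})$ products for every $p\in[1,\infty]$, and left open both the randomized case and the right rate for $p=\infty$. We prove that randomized algorithms need $\tilde\Omega(\epsilon^{-\max\{2/3,\,p/(p+2)\}})$ products. This is a polynomial improvement for every $p>4$, and it settles the randomized complexity of box-simplex games at $\tilde\Theta(1/\epsilon)$. Deterministic algorithms need $\Omega(\epsilon^{-p/(p+1)})$ products, and one would expect this bound to survive randomization too. We show that it does not: for every $2<p<\infty$, a randomized algorithm uses polynomially fewer products than any deterministic one. The exact randomized exponent in this range remains open.
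\end{abstract}

\section{Introduction}

Fix $p\in[1,\infty]$ with dual exponent $q$, and let $A\in\R^{n\times d}$ have rows of $\ell_q$ norm at most one. We consider the matrix game
\begin{equation}\label{eq:game}
\gamma_A:=\max_{\|w\|_p\le1}\ \min_{y\in\Delta^{n-1}}y^\top Aw=\max_{\|w\|_p\le1}\ \min_{i\in[n]}(Aw)_i ,
\end{equation}
where $\Delta^{n-1}$ is the probability simplex. We ask how many products with $A$ and $A^\top$ it takes to find an $\epsilon$-suboptimal $w$. The case $p=2$ is max-margin linear separation, and $p=1$ captures zero-sum games. The case $p=\infty$ gives box-simplex games, which underlie fast algorithms for flows and optimal transport.

Kornowski and Shamir \cite{KS} showed that, for every $p$, a deterministic algorithm with $T$ queries fails to find $w$ with $Aw>0$ on some matrix with $\gamma_A=\tilde\Omega(T^{-3/2})$. So $\tilde\Omega(\epsilon^{-2/3})$ queries are necessary. For $p\in\{1,2\}$ this is matched by Karmarkar, O'Carroll and Sidford \cite{KOS26}. Two questions are left open in \cite{KS}. One is whether randomized algorithms obey such a bound. The other is the gap at $p=\infty$, where the best algorithms take $\tilde O(1/\epsilon)$ iterations \cite{She17,JT23}. Wu and Fang \cite{WF} recently answered the first question for $p\in\{1,2\}$. We know of no randomized lower bound for (\ref{eq:game}) with an exponent above $2/3$, for any $p$.

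\paragraph{Our contributions.}
\begin{itemize}
\item \textbf{A stronger lower bound, for randomized algorithms (Theorem~\ref{thm:lower}).} For every $p$, a randomized algorithm with $T$ queries fails on some matrix of polynomial size with
\[
\gamma_A=\tilde\Omega\big(T^{-\min\{3/2,\ 1+2/p\}}\big).
\]
Up to logarithms and the size of the matrix, this contains the main theorem of \cite{KS}, and it improves the exponent for all $p>4$. At $p=\infty$ it is tight, and it holds even if polynomially many queries may be made in parallel.

\item \textbf{Randomization helps when $2<p<\infty$ (Theorem~\ref{thm:upper}).} A simple variant of the construction in \cite{KS} defeats deterministic algorithms already at $\gamma_A\approx T^{-1-1/p}$. The natural strengthening of our lower bound would give the same rate for randomized algorithms, since the two models have equal exponents at $p=2$. We disprove this. For each $2<p<\infty$ there is $c_p>0$ such that a randomized algorithm reaches error $\tilde O(T^{-1-1/p-c_p})$.
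\end{itemize}
For $2<p<\infty$ the optimal randomized error therefore lies between $T^{-1-\min\{1/2,\,2/p\}}$ and $T^{-1-1/p-c_p}$, up to logarithms. We do not close this gap.

\section{Preliminaries}

\paragraph{Notation.}
Inequalities, powers and quotients of vectors are entrywise, and $|A|$ is the entrywise absolute value. For a positive vector $\lambda$ we write $\wn{x}{\lambda}^2=\sum_j\lambda_jx_j^2$. The letters $c,C$ denote positive constants that may change from line to line. They are universal in the lower bounds and may depend on $p$ in the upper bounds. Tildes hide powers of $\log(ndT/\epsilon)$. Other symbols are local to each construction or algorithm.

\paragraph{Oracle complexity.}
A \emph{query} is a pair $(y,w)\in\R^n\times\R^d$, and its answer is $(A^\top y,Aw)$. This is the two-sided oracle of \cite{KS}. We count queries and allow unlimited computation. An algorithm uses $R$ \emph{rounds} if its queries come in $R$ batches, each chosen before any of its answers is seen.

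A matrix is \emph{admissible} if its rows have $\ell_q$ norm at most one. A vector $w$ is a \emph{separator} if $Aw>0$. When $\gamma_A>\epsilon$, every $\epsilon$-suboptimal point is a separator. Hard instances extend to larger $n,d$ by repeating a row and adding zero columns. We use two known facts about standard Gaussian matrices.

\begin{fact}[see \cite{SER18,BHSW20,WF}]\label{fact:post}
Query such a matrix adaptively, and let $\mathcal L,\mathcal R$ be the spans of the left and right queries. Given the transcript, the block of the matrix from $\mathcal R^\perp$ to $\mathcal L^\perp$ is standard Gaussian.
\end{fact}

\begin{fact}[\cite{Sza91}; see also \cite{WF}]\label{fact:edge}
If $G$ is $k\times k$ and $0<\alpha\le1$, then $c\alpha\le\Pr(\sigma_{\min}(G)\le\alpha/\sqrt k)\le C\alpha$.
\end{fact}

\subsection*{Additional related work}

\paragraph{Lower bounds.}
Our main construction combines pointer chasing \cite{NW93} with the parity encoding behind the hidden matching and hypermatching problems \cite{GKKRW08,VY11}. What is new is a way to express the decoding by linear inequalities that lose almost nothing from one pointer to the next. The $T^{-3/2}$ part of our bound rests on the hidden Gaussian block argument of \cite{BHSW20,WF}. For the related packing and covering problems, Diakonikolas and Kornowski \cite{DK26} proved a deterministic $1/\epsilon$ lower bound using vectors supported on blocks, as does our warm up.

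\paragraph{Algorithms.}
Learning a model of $A$ while optimizing, with an amortized count of the model's mistakes, is the idea of \cite{KOS25,KOS26}. Our algorithm also borrows extragradient steps \cite{Nem04}, the doubling of violated constraints \cite{Cla95}, $p$-norm online regression \cite{Gen03}, stable sketches \cite{Ind06}, precision sampling \cite{AKO11} and iterative refinement \cite{AKPS19}. Linear sketches can fail when reused adaptively \cite{HW13}. We avoid this through the stability of perturbed minimizers \cite{KV05}.

\section{Warm up: Deterministic algorithms}

We first record the deterministic baseline. It is the chain of \cite{KS} with its links placed on disjoint blocks, and we include it for comparison.

\begin{proposition}\label{prop:det}
Let $T\ge1$ and $n,d\ge2(T+1)^2$. For every deterministic algorithm with $T$ queries there is an admissible $A$ with $\gamma_A\ge\frac13(T+2)^{-1-1/p}$ on which its output is not a separator.
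\end{proposition}

\begin{proof}
The columns are a coordinate $w_0$ and $T+1$ blocks of size $T+2$. Let $u_0$ be the basis vector of $w_0$. For $1\le t\le T+1$, the vector $u_t$ will have unit $\ell_q$ norm and lie in block $t$. For $0\le t\le T$, the vector $v_t\in\R^{T+1}$ will have unit $\ell_\infty$ norm. The rows of $A$ are the forms
\[
\tfrac13\Big(\tfrac{w_0}{T+1}\pm v_{t,i}\ip{u_{t+1}-u_t,w}\Big),\qquad 0\le t\le T,\quad i\in[T+1].
\]
Fix any $v_0$. On seeing query $t$, choose $u_t$ orthogonal to the first $t$ right queries. Choose $v_t$ orthogonal to the $t$ vectors $y^+-y^-$, where $y^\pm$ are the weights that a left query so far puts on the $\pm$ rows of group $t$. The answer then involves only vectors already chosen. Treat the output $w$ as right query $T+1$, so that $\ip{u_{T+1},w}=0$.

A separator would have $w_0>0$ and $|\ip{u_{t+1}-u_t,w}|<w_0/(T+1)$ for all $t$. Summing gives $w_0<w_0$, which is impossible. On the other hand, some $w^*$ with $\|w^*\|_p=(T+2)^{1/p}$ has $\ip{u_t,w^*}=1$ for all $t$, and every row equals $1/(3T+3)$ there.
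\end{proof}

\section{A lower bound for randomized algorithms}

\begin{theorem}\label{thm:lower}
There is a universal $C$ such that the following holds for all $p\in[1,\infty]$, $T\ge C$ and $n,d\ge T^C$. For every randomized algorithm with $T$ queries there is an admissible $A\in\R^{n\times d}$ with
\[
\gamma_A\ge\frac{T^{-\min\{3/2,\ 1+2/p\}}}{C\log^8T}
\]
on which it returns a separator with probability at most $1/10$.
\end{theorem}

The theorem follows from the next two propositions, with $R=T$ in the first.

\begin{proposition}\label{prop:pointer}
If the algorithm makes its $T$ queries in $R\le T$ rounds, the conclusion of Theorem~\ref{thm:lower} holds with
\[
\gamma_A\ge\frac1{C\,R^{1+1/p}\,T^{1/p}\log^8T}.
\]
This remains true if the algorithm may also query $|A|$.
\end{proposition}

\begin{proposition}\label{prop:gauss}
The conclusion of Theorem~\ref{thm:lower} holds with $\gamma_A\ge1/(CT^{3/2}\log T)$, already for $n,d\ge CT$.
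\end{proposition}

The main work is in Proposition~\ref{prop:pointer}. Random queries expose all the links of the warm-up chain at once, so the links must be hidden. We place each link among many decoy rows, and let it store the address of the next link in encrypted form. The key is the row itself. Reading the row reveals the key, but right queries only give a short sketch of it, which is useless for decryption. Public rows of $A$ then force every separator to carry out the decryption.

\begin{construction}\label{con}
Let $k$ be a prime between $C_0T\log^4T$ and $2C_0T\log^4T$, for a large constant $C_0$. Put
\begin{gather*}
m=R+1,\qquad N=k^{24},\qquad V=2k^2,\qquad L=\lceil\log_2N\rceil,\\
r=\lceil6\log_2k\rceil,\qquad s=\lfloor k/(16L)\rfloor,\qquad\kappa=1/(200mrL).
\end{gather*}
An \emph{address} $b$ is one of the $N$ polynomials of degree below $24$ over $\F_k$. Each has a distinct binary name $(b_1,\dots,b_L)$.

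A \emph{record} consists of a uniform key $X\in\{0,1\}^{\F_k}$, independent uniform tuples $e^{l,i}\in\F_k^r$, and bits $c^{l,i}$, for $l\in[L]$ and $i\in[s]$. The record is \emph{null} if its bits are uniform and independent of the rest. It \emph{carries} the address $b'$ if
\[
c^{l,i}=b'_l\oplus X_{e^{l,i}_1}\oplus\dots\oplus X_{e^{l,i}_r}\qquad\text{for all }l,i.
\]

Draw independent uniform addresses $a_1,\dots,a_{m+1}$. \emph{Layer} $t\in[m]$ has one independent record for each address. Record $a_t$ carries $a_{t+1}$, and the others are null. Let $K_t\in\{0,1\}^{N\times V}$ have columns indexed by $\F_k\times\F_k\times\{0,1\}$. Its row $b$ indicates the set $\{(v,b(v),X_v):v\in\F_k\}$, where $X$ is the key of record $b$. With independent standard Gaussian matrices $G_t$, let
\[
B_t=K_t+V^{-1}\one\one^\top+V^{-2}G_t .
\]

The coordinates of $w$ are a scalar $x$, scalars $z_{t,b}$ for $t\le m+1$, and, for $t\le m$, scalars $h_{t,b}$ and $\pi_{t,b,l,\beta}$ (with $\beta\in\{0,1\}$) and a vector $u_t\in\R^V$. Consider these linear forms, over all $t\in[m]$ and addresses $b,b'$:
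\begin{enumerate}
\item[(F1)] $x$, \ $z_{1,a_1}-x$, \ and $x-z_{m+1,b}-z_{m+1,b'}$ for $b\ne b'$;
\item[(F2)] $h_{t,b}-z_{t,b}-\frac rs(B_tu_t)_b$;
\item[(F3)] every coordinate of $u_t$;
\item[(F4)] $\sum_{j=1}^ru_t(e_j,b(e_j),\xi_j)-\pi_{t,b,l,\beta}$, for each tuple $e=e^{l,i}$ of record $b$ in layer $t$ and each $\xi\in\{0,1\}^r$, where $\beta=c^{l,i}\oplus\xi_1\oplus\dots\oplus\xi_r$;
\item[(F5)] $z_{t+1,b'}-h_{t,b}+\sum_{l=1}^L\pi_{t,b,l,b'_l}$.
\end{enumerate}
The rows of $A$ are obtained by adding $\kappa x$ to each form and dividing by $40rL$.
\end{construction}

The matrix has at most $k^{50}$ rows and columns. One may read $u_t(v,b(v),\xi)$ as a fine for claiming that $X_v=\xi$. By (F2), fines on true claims must be paid for. By (F4) and (F5), the value of $z$ passes, less the fines, to any address that a set of claims decodes to. The first lemma makes this precise.

\begin{lemma}\label{lem:valid}
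With probability $1-o(1)$ as $T\to\infty$, all $B_t$ are nonnegative, $A$ is admissible, $\gamma_A$ obeys the bound of Proposition~\ref{prop:pointer}, and every separator satisfies $a_{m+1}=\arg\max_bz_{m+1,b}$.
\end{lemma}

The second lemma says that a layer is uninformative to someone who does not know where to look.

\begin{lemma}\label{lem:hide}
Fix an address $b'$ and let $a$ be uniform. An observer receives all tuples and bits of one layer, and makes $T$ adaptive queries to its matrix $B$. Let $\mathsf P$ be the joint law of $a$ and the observer's view, including its random bits, when record $a$ carries $b'$ and the others are null. Let $\mathsf N$ be this law when all records are null. Then $\TV(\mathsf P,\mathsf N)=O(k^{-2})$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:pointer}]
Give the algorithm all tuples and bits, and then $a_1$. This determines every row except (F2), so a query to $A$ can be answered with one query to each $B_t$. When the $B_t$ are nonnegative, so can a query to $|A|$. We show that with this access, $R$ rounds give probability $o(1)$ of guessing $a_{m+1}$. Lemma~\ref{lem:valid} and averaging then produce the required matrix.

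For $0\le j\le m$ define an experiment $\mathcal E_j$. Layers $t>j$ are as in the construction. Each layer $t\le j$ starts with all records null. Just before round $t$, its matrix is redrawn from the conditional law of $B_t$ in the construction, given $a_t,a_{t+1}$, the layer's tuples and bits, and its query-answer pairs so far. (Where this law is undefined, choose it arbitrarily.) Thus $\mathcal E_0$ is the real experiment.

Compare $\mathcal E_{j-1}$ with $\mathcal E_j$, conditionally on all addresses except $a_j$. Outside layer $j$, the address $a_j$ first influences the answers of round $j-1$, or the announcement of $a_1$ if $j=1$. By then all queries of rounds up to $j-1$ are fixed. So through round $j-1$, the rest of the experiment acts on layer $j$ as an observer in the sense of Lemma~\ref{lem:hide}. Given $a_j$ and that observer's view, the remainder of the run has the same law in both experiments. Hence their transcripts, jointly with the addresses, are $O(k^{-2})$-close.

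In $\mathcal E_m$, layer $m=R+1$ is null during all $R$ rounds, so the output is independent of $a_{m+1}$. The real success probability is therefore at most $1/N+O(m/k^2)=o(1)$.
\end{proof}

\section{A faster randomized algorithm for $2<p<\infty$}\label{sec:upper}

\begin{theorem}\label{thm:upper}
For every $2<p<\infty$ there are $c_p>0$ and a randomized algorithm with the following guarantee. For any admissible $A$ and $\epsilon\in(0,1/2)$, it makes
\[
\tilde O\big(\epsilon^{-1/(1+1/p+c_p)}\big)
\]
queries, and with probability at least $2/3$ returns $w$ with $\|w\|_p\le1$ and $\min_i(Aw)_i\ge\gamma_A-\epsilon$.
\end{theorem}

Let $\sigma=1-2/p=2/q-1$. For $\omega\in\R^d_{\ge0}$ write $D_\omega(w)=\sum_j(\omega_j^\sigma w_j^2+|w_j|^p)$. We derive the theorem in Section~\ref{sec:refine} from a version in which the norm constraint may be violated by a constant factor.

\begin{proposition}\label{prop:feas}
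Let $T\ge C$. Given $b\in\R^n$ and $\omega\ge0$, suppose some $w^*$ satisfies $Aw^*\ge b$ and $D_\omega(w^*)\le1$. With $\tilde O(T)$ queries and probability at least $0.9$, one can find $w$ with
\[
D_\omega(w)\le C\qquad\text{and}\qquad Aw\ge b-C\log(2n)\,T^{-1-1/p-c_p}\,\one .
\]
\end{proposition}

The algorithm takes proximal steps. Rows that have been violated in the past receive weights $m_i$, and we learn a model $\hat A$ that is accurate for these weights. All other rows enter a step through a small $\ell_1$ ball of dual variables. Ignoring that ball allows step size about $T^{1/p}$, which is the deterministic rate. We gain a factor $\Gamma=T^{c_p}$ by optimizing over the ball with a random sketch of $A$ that is taken only once.

Set
\[
\eta=\Gamma T^{1/p},\qquad\mu=\Gamma^{2/\sigma}/T,\qquad\alpha=\eta\mu,\qquad Z=\{z\in\R^n_{\ge0}:\|z\|_1\le\mu\}.
\]
Then $\eta^2\mu^{-\sigma}=T$, while $T\alpha^q$ and $\Upsilon:=\eta\alpha^{q/p}$ are fixed positive powers of $\Gamma$. We take $c_p\le\sigma/2$, so $4/T\le\mu\le1$ for large $T$. For row weights $m$ and column weights $\nu$, define
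\[
H(s)=\sum_im_i\max_{0\le t\le1}\big(ts_i-\tfrac12t^2\big),\qquad
\Psi_\nu(\theta)=\frac1q\sum_j\big(\theta_j^2+\nu_j^{2/q}\big)^{q/2}.
\]
The model will always satisfy
\begin{equation}\label{eq:model}
\eta\wn{(A-\hat A)x}{m}\le\wn{x}{\nu^\sigma}\ \text{ for all }x,\qquad
\sum_im_i|\hat A_{ij}|^q\le16\nu_j\ \text{ for all }j.
\end{equation}
A \emph{refresh} restores (\ref{eq:model}) after $m$ has grown by $\Delta m$.

\begin{algo}\label{alg}
Start with $s=0$, $\theta=0$, $m=\one/n$, $\nu=\omega$, and refresh with $\Delta m=m$. Repeat the following until $T$ iterations have had $\lambda=1$.
\begin{enumerate}
\item \emph{Step.} Let $E=A-\hat A$, $\bar y=\nabla H(s)$ and $\bar x=\nabla\Psi_\nu(\theta)$. One query gives $E^\top\bar y$ and $E\bar x$. For $0\le y\le m$ and $z\in Z$, put
\begin{align*}
\hat\theta(y,z)&=\theta+\eta\big(\hat A^\top y+E^\top\bar y+A^\top z\big),\\
F(y,z)&=\Psi_\nu(\hat\theta(y,z))+\tfrac12\wn{y}{1/m}^2-\ip{s+\eta b,y+z}+\eta\ip{E\bar x,y},
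\end{align*}
and $G(z)=\min_yF(y,z)$. Select $z\in Z$ with $G(z)\le\min_ZG+\xi\alpha^q$, where $\xi=(C_1T\alpha^q)^{-p}$ for a large constant $C_1$. Let $y$ minimize $F(\cdot,z)$, and set
\[
x=\nabla\Psi_\nu(\hat\theta(y,z)),\qquad s^+=s+\eta(b-Ax),\qquad\theta^+=\theta+\eta A^\top(y+z).
\]
\item \emph{Move.} Move $(s,\theta)$ a fraction $\lambda$ of the way to $(s^+,\theta^+)$, where $\lambda\le1$ is as large as possible subject to $\max_is_i\le2$.
\item \emph{Checkpoint.} If $\max_is_i=2$, then for every $i$ with $s_i\ge1$, subtract $1$ from $s_i$ and double $m_i$. Then refresh.
\end{enumerate}
Return the average of the points $x$, weighted by the corresponding $\lambda$.
\end{algo}

The analysis uses the potential
\[
P=H(s)+\mu\|s_+\|_\infty+\Psi_\nu(\theta)-\Psi_\omega(0)-\ip{\theta,w^*},
\]
where $s_+$ is the positive part of $s$. Three lemmas control the steps, the refreshes and the selections.

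\begin{lemma}\label{lem:step}
If (\ref{eq:model}) holds, then $P(s^+,\theta^+)\le P(s,\theta)+1/T$.
\end{lemma}

\begin{lemma}\label{lem:refresh}
While $\|m\|_1=O(1)$, any $O(T)$ refreshes can be carried out with $\tilde O(T)$ queries in total and success probability $0.99$. Each adds to $\nu$ a positive vector of $\ell_1$ norm at most $\frac14\|\Delta m\|_1+\frac\mu2$.
\end{lemma}

\begin{lemma}\label{lem:select}
There is $C_p$, depending only on $p$, such that the selections of $O(T)$ steps can be carried out with $O(T)+\tilde O(\Gamma^{C_p})$ queries in total and success probability $0.95$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:feas}]
Take $c_p=\min\{1/C_p,\sigma/2\}$. We argue inductively along the run, on the event that refreshes and selections succeed.

Differentiating gives $\Psi_\omega(\theta)-\Psi_\omega(0)\ge c\sum_j\min\{\omega_j^{-\sigma}\theta_j^2,|\theta_j|^q\}$. By Young's inequality, $\ip{\theta,w^*}\le\frac12(\Psi_\omega(\theta)-\Psi_\omega(0))+C$. Since $\nu\ge\omega$,
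\begin{equation}\label{eq:Plow}
P\ge\tfrac12\big(\Psi_\nu(\theta)-\Psi_\omega(0)\big)-C\ge-C .
\end{equation}
Also, adding $\Delta\nu\ge0$ to $\nu$ raises $\Psi_\nu$ by at most $\|\Delta\nu\|_1$, because its $j$th term is $1/q$ times the $\ell_{2/q}$ norm of $(|\theta_j|^q,\nu_j)$. In particular $P\le1$ after the first refresh.

By Lemma~\ref{lem:step} and convexity, a move raises $P$ by at most $1/T$. At a checkpoint, the term of $H$ for a doubled row changes from $m_i(s_i-\frac12)$ to $m_i(s_i-1)^2$. As $s_i\in[1,2]$, it drops by at least $m_i/2$. The term $\mu\|s_+\|_\infty$ drops by $\mu$. Including its refresh, a checkpoint thus lowers $P$ by at least $\frac14\|\Delta m\|_1+\frac\mu2$.

Every iteration with $\lambda<1$ ends in a checkpoint, and $\mu\ge4/T$. After $J$ checkpoints we therefore have
\[
P\le2-\tfrac\mu4J-\tfrac14(\|m\|_1-1).
\]
With (\ref{eq:Plow}) this gives $\|m\|_1=O(1)$ and $J=O(T)$. So Lemmas~\ref{lem:refresh} and~\ref{lem:select} apply, and the run makes $\tilde O(T)$ queries. We halt it if it exceeds this budget.

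Each row is doubled, and hence shifted, at most $\log_2(Cn)$ times. At the end $s\le2$, so $\eta\sum\lambda(b-Ax)\le(2+\log_2(Cn))\one$. Since $\sum\lambda\ge T$, this is the claimed bound on $Aw$.

It remains to bound $D_\omega(x)$ for each step, as $D_\omega$ is convex. Write $\bar\Psi=\Psi_\nu-\Psi_\nu(0)$ and $\hat\theta=\hat\theta(y,z)$. By (\ref{eq:Plow}) and Lemma~\ref{lem:step}, $\bar\Psi(\theta^+)\le C$. Since $\theta^+-\hat\theta=\eta E^\top(y-\bar y)$, the dual form of (\ref{eq:model}) gives
\[
\wn{\theta^+-\hat\theta}{\nu^{-\sigma}}^2\le\wn{y-\bar y}{1/m}^2\le\|m\|_1\le C.
\]
The smoothness bounds (\ref{eq:smooth}) and (\ref{eq:self}) below then give $\bar\Psi(\hat\theta)\le C$ and $D_\omega(x)\le D_\nu(x)\le C\bar\Psi(\hat\theta)\le C$.
\end{proof}

\section{Applications}

\subsection{Box-simplex games}

\begin{corollary}
For $p=\infty$ and $n,d$ sufficiently large polynomials in $1/\epsilon$, the randomized oracle complexity of (\ref{eq:game}) is $\tilde\Theta(1/\epsilon)$. Moreover, algorithms with $\mathrm{poly}(1/\epsilon)$ queries to $A$ and $|A|$ need $\tilde\Omega(1/\epsilon)$ rounds on matrices of polynomial size.
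\end{corollary}

The methods of \cite{She17,JT23} use products with $|A|$, so the second statement shows that their iteration counts are nearly optimal.

\begin{proof}
The lower bounds are Proposition~\ref{prop:pointer}. For an upper bound without access to $|A|$, take a guess $\gamma\in[0,\gamma_A]$. Run Algorithm~\ref{alg} with $q=\sigma=1$, $\omega=0$, $\mu=0$, $\hat A=0$, $\eta=1/4$ and $b=\gamma\one$. Let a refresh consist only of the column mass update in Section~\ref{sec:refresh}, and discard zero columns.

Then $\sum_im_i|A_{ij}|\le16\nu_j$, so (\ref{eq:model}) holds by Cauchy--Schwarz. As $Z=\{0\}$, inequality (\ref{eq:gap}) shows that moves do not raise $P$. Checkpoints lower it by $\frac14\|\Delta m\|_1$, and $P\ge0$ because $\Psi_\nu(\theta)\ge\|\theta\|_1$. Hence $\|m\|_1=O(1)$.

A step raises each $s_i$ by at most $1/2$, so every iteration following a checkpoint has $\lambda=1$, and there are $O(T)$ iterations. Every $x$ lies in $[-1,1]^d$, and as before $Aw\ge(\gamma-O(\log(2n)/T))\one$. Binary search over $\gamma$ completes the proof.
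\end{proof}

\subsection{Deterministic versus randomized algorithms}

Proposition~\ref{prop:det} and Theorem~\ref{thm:upper} give the following.

\begin{corollary}
For every $2<p<\infty$ there is $\delta>0$ such that, with $n=d=\lceil\epsilon^{-3}\rceil$, finding an $\epsilon$-suboptimal point takes $\Omega(\epsilon^{-p/(p+1)})$ queries deterministically, but only $O(\epsilon^{-p/(p+1)+\delta})$ queries with randomization.
\end{corollary}

\section{Proofs}

\subsection{Proof of Proposition~\ref{prop:gauss}}

Let $k=4T+2$ and let $\delta$ be a small constant. Draw standard Gaussians $G\in\R^{k\times k}$ and $b\in\R^k$, and reveal $b$. For $w=(x_0,x)$, the rows of $A$ are
\[
\delta k^{-1/2-1/p}x_0\pm\big(G_ix-k^{-1/p}b_ix_0\big),\qquad i\in[k],
\]
divided by $Ck^{1/q}\sqrt{\log k}$. With probability $0.99$ they are admissible.

The vector $G^{-1}b$ has a uniform direction and norm distributed as $\|b\|_2/|g|$, for an independent standard normal $g$. So with probability $0.99$, the point $w^*=(k^{1/p},G^{-1}b)$ has $\ell_p$ norm $O(k^{1/p}\sqrt{\log k})$. This gives $\gamma_A\ge c\delta/(k^{3/2}\log k)$. A separator has $x_0>0$, and after scaling to $x_0=k^{1/p}$ it satisfies $\|Gx-b\|_2\le\delta$. It suffices to show that $T$ queries to $G$ produce such an $x$ with probability $O(\delta)$.

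Append the right query $x$, and the right query $G^\top y$ for each left query $y$. Then $G^\top\mathcal L\subseteq\mathcal R$ and $\dim\mathcal R\le k/2$. Put $\mathcal R_0=\mathcal R\cap(G^\top\mathcal L)^\perp$, and let $\mathcal F$ be the orthogonal complement of $G\mathcal R_0$ in $\mathcal L^\perp$. These spaces are known from the transcript, and $\dim\mathcal F=\dim\mathcal R^\perp$ almost surely. By Fact~\ref{fact:post}, the block $G'$ of $G$ from $\mathcal R^\perp$ to $\mathcal F$ is a fresh square Gaussian matrix of size at least $k/2$. For $z\in\mathcal R^\perp$ we have $Gz\in\mathcal L^\perp$, so $G'z=G(z-z_0)$ for some $z_0\in\mathcal R_0$. Hence $\sigma_{\min}(G)\le\sigma_{\min}(G')$.

Fix $M>0$, and let $\mathcal S$ be the event that $\|Gx-b\|_2\le\delta$ and $\|x\|_2\le M\sqrt k$. It is determined by the transcript. By Fact~\ref{fact:edge},
\[
\Pr\big(\mathcal S,\ \sigma_{\min}(G)\le\alpha/\sqrt k\big)\ge c\alpha\Pr(\mathcal S).
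\]
On the event on the left, the bottom left singular vector $u$ of $G$ satisfies $|\ip{u,b}|\le\delta+\alpha M$. But $\ip{u,b}$ is standard normal and independent of $G$, so the left side is at most $C\alpha(\delta+\alpha M)$. Divide by $\alpha$, let $\alpha\to0$, and then let $M\to\infty$. \qed

\subsection{Proof of Lemma~\ref{lem:valid}}

With probability $1-o(1)$, all entries of all $G_t$ are at most $V$ in magnitude, so $0\le B_t-K_t\le2/V$. The number of occurrences of a given $v$ in the tuples of a record is binomial with mean at most $r/16$. It exceeds $r$ with probability at most $(e/16)^r\le k^{-12}$. We may thus also assume that in record $a_t$ of each layer $t$, every $v$ occurs at most $r$ times. Since $rk/s\le32rL$, each row of $A$ has $\ell_1$ norm at most one. So $A$ is admissible.

\paragraph{The margin.}
Let $X$ be the key of record $a_t$ in layer $t$. Set the following coordinates to $1$ and all others to $0$:
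\[
x,\qquad z_{t,a_t},\qquad h_{t,a_t},\qquad\pi_{t,a_t,l,\beta}\ \text{ for }\beta\ne(a_{t+1})_l,\qquad u_t(v,a_t(v),1-X_v)\ \text{ for }v\in\F_k.
\]
The forms (F1) and (F3) are nonnegative. If the $\pi$ variable in (F4) equals $1$, then $b=a_t$ and some $\xi_j$ differs from $X_{e_j}$, so the sum is at least $1$. In (F5) with $b=a_t$, either $b'=a_{t+1}$ or some bit of $b'$ is wrong, and in both cases the form is nonnegative. For $b\ne a_t$ it is trivially so.

For (F2), we have $(K_tu_t)_{a_t}=0$, and $(K_tu_t)_b\le23$ for $b\ne a_t$, since distinct addresses agree at no more than $23$ points. The matrix $B_t-K_t$ contributes at most $2k/V\le1$. So (F2) is at least $-24r/s\ge-\kappa/2$, as $C_0$ is large.

Every row is therefore at least $\kappa/(80rL)$, at a point with at most $2mk$ nonzero entries. This gives $\gamma_A\ge\kappa/(80rL(2mk)^{1/p})$, as required.

\paragraph{Decoding.}
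A separator has $x>0$. Scale it to $x=1$, so that every form is at least $-\kappa$. Fix $t$, and put $U_v=u_t(v,a_t(v),X_v)$. By (F2) and (F3),
\[
h_{t,a_t}\ge z_{t,a_t}+\frac rs\sum_vU_v-3\kappa .
\]
Apply (F4) with $b=a_t$ and $\xi_j=X_{e_j}$, for which $\beta=(a_{t+1})_l$. Average over $i$ and sum over $l$. Since $U_v+\kappa\ge0$ and each $v$ occurs at most $r$ times,
\[
\sum_l\pi_{t,a_t,l,(a_{t+1})_l}\le L\kappa+\frac rs\sum_v(U_v+\kappa).
\]
In (F5) the two sums of $U_v$ cancel, leaving $z_{t+1,a_{t+1}}\ge z_{t,a_t}-40rL\kappa$. Hence $z_{m+1,a_{m+1}}\ge1-\kappa-\frac15\ge\frac34$. By (F1), all other $z_{m+1,b}$ are below $\frac12$. \qed

\subsection{Proof of Lemma~\ref{lem:hide}}

\paragraph{A simpler oracle.}
After removing the known offset, $B=K+\tau G$ with $\tau=V^{-2}$. Process right and left queries one at a time. We may assume that each is a unit vector orthogonal to the earlier ones on its side. By Fact~\ref{fact:post}, the new information in $Bu$ is the projection of $Ku+\tau g$ off the earlier left queries, where $g$ is a fresh Gaussian. The same holds on the other side. So the view can be simulated from answers $Ku+\tau g$ and $K^\top y+\tau g'$ with independent noise.

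Next round each $u$ to the grid $k^{-24}\mathbb Z^V\cap[-1,1]^V$. This moves $Ku$ by at most $k^{-11}$ in Euclidean norm, and so changes the law of the view by $O(Tk^{-11}/\tau)=O(k^{-6})$. It now suffices to treat an observer who makes $T$ right queries from the grid, answered exactly, and $T$ unit left queries, answered with noise. Fix its random bits, and keep the names $\mathsf P,\mathsf N$.

\paragraph{One record, fixed right queries.}
Fix a list $U$ of $T$ grid vectors and an address $b$. The answers $Y=((Ku)_b)_{u\in U}$ are a function of the key $X$, with at most $k^{26T}\le2^{k/16}$ values. Let $\delta$ be the distance between the laws of (tuples, bits, $Y$) when the record carries $b'$ and when it is null. We claim that $\delta\le k^{-2}$.

This is a collision probability computation. Let $X'$ be a conditionally independent copy of $X$ given $Y$, and let $\rho=\frac1k\sum_v(-1)^{X_v+X'_v}$. A uniform tuple gives equal parities on $X$ and $X'$ with probability $(1+\rho^r)/2$. There are $Ls\le k/16$ tuples, so by Cauchy--Schwarz,
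\[
4\delta^2\le\E(1+\rho^r)^{Ls}-1 .
\]
Given $X$ and $Y=y$, the copy $X'$ is uniform on a set of density $\Pr(Y=y)$. By Hoeffding's inequality, $|\rho|>1/2$ has conditional probability at most $2e^{-k/8}/\Pr(Y=y)$. Summing over $y$,
\[
4\delta^2\le\big(e^{k2^{-r}}-1\big)+2^{k/16}\cdot2^{k/16}\cdot2e^{-k/8}\le k^{-4}.
\]

Let $\Lambda_b(U)$ be the likelihood ratio of these two laws, evaluated at record $b$, and put $f_b(U)=(1-\Lambda_b(U))_+$. For null records, the variables $f_b(U)\in[0,1]$ are independent over $b$ and have mean at most $k^{-2}$. There are at most $(3k^{24})^{VT}$ lists $U$, and $N=k^{24}$. Hoeffding's maximal inequality gives
\begin{equation}\label{eq:allU}
\E\max_U\frac1N\sum_bf_b(U)\le2k^{-2}.
\end{equation}

\paragraph{Left queries.}
Define $\mathsf P',\mathsf N'$ like $\mathsf P,\mathsf N$, except that left answers omit row $a$ of $K$. Let $D=(\sqrt k/\tau)\sum|y_a|$, summed over the left queries. Omitting the row changes the law of one answer by at most $\sqrt k|y_a|/\tau$. Coupling the runs until the partial sum of $D$ exceeds $k^{-3}$, we get
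\[
\TV(\mathsf N,\mathsf N')\le k^{-3}+\mathsf N(D>k^{-3}),\qquad
\TV(\mathsf P,\mathsf P')\le k^{-3}+\mathsf P'(D>k^{-3}).
\]
Under $\mathsf N$, the address $a$ is independent of the view. Hence $\E D\le T\sqrt{k/N}/\tau\le k^{-6}$, and $\TV(\mathsf N,\mathsf N')\le2k^{-3}$.

In the primed experiments, record $a$ affects the view only through its tuples, its bits and its right answers. So $d\mathsf P'/d\mathsf N'=\Lambda_a(U)$, where $U$ is the list of right queries in the view. By (\ref{eq:allU}),
\[
\TV(\mathsf P',\mathsf N')=\E_{\mathsf N'}f_a(U)\le\E_{\mathsf N}f_a(U)+2k^{-3}=O(k^{-2}).
\]
It follows that $\mathsf P'(D>k^{-3})=O(k^{-2})$, and thus $\TV(\mathsf P,\mathsf P')=O(k^{-2})$. The triangle inequality finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:step}}

We first note the smoothness of $\Psi_\nu$. Let $\phi$ be its $j$th term, possibly translated and with an affine function subtracted. Before translation, $0\le\phi''(t)\le\min\{\nu_j^{-\sigma},|t|^{q-2}\}$. Hence $|\phi'(t+u)-\phi'(t)|\le C|u|^{q-1}$, and
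\begin{equation}\label{eq:smooth}
0\le\phi(t+u)-\phi(t)-\phi'(t)u\le\min\big\{\tfrac12\nu_j^{-\sigma}u^2,\ C|u|^q\big\}.
\end{equation}
If $\phi\ge0$, optimizing over $u$ gives
\begin{equation}\label{eq:self}
\nu_j^\sigma\phi'(t)^2+|\phi'(t)|^p\le C\phi(t).
\end{equation}

A convex $f$ whose Hessian is at most $\diag(\lambda)$ satisfies, for all $u,\hat u,u^+$,
\[
f(u^+)-f(u)\le\ip{\nabla f(\hat u),u^+-u}+\tfrac12\wn{u^+-\hat u}{\lambda}^2-\tfrac12\wn{\nabla f(\hat u)-\nabla f(u)}{1/\lambda}^2 .
\]
This is the sum of the two standard smoothness inequalities at $\hat u$. The optimality of $y$ says that $y=\nabla H(\hat s)$, where $\hat s=s^++\eta E(x-\bar x)$. Also $\theta^+=\hat\theta(y,z)+\eta E^\top(y-\bar y)$. Therefore
\begin{align*}
H(s^+)-H(s)&\le\ip{y,s^+-s}+\tfrac12\eta^2\wn{E(x-\bar x)}{m}^2-\tfrac12\wn{y-\bar y}{1/m}^2,\\
\Psi_\nu(\theta^+)-\Psi_\nu(\theta)&\le\ip{x,\theta^+-\theta}+\tfrac12\eta^2\wn{E^\top(y-\bar y)}{\nu^{-\sigma}}^2-\tfrac12\wn{x-\bar x}{\nu^\sigma}^2 .
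\end{align*}
By (\ref{eq:model}) and its dual form, the four quadratic terms have a nonpositive sum.

Let $g=\max_{z'\in Z}\ip{z'-z,s^+}$. Since $\mu\|s_+\|_\infty=\max_{z'\in Z}\ip{z',s}$, this term of $P$ grows by at most $\ip{z,s^+-s}+g$. Adding up,
\begin{equation}\label{eq:gap}
P(s^+,\theta^+)-P(s,\theta)\le\eta\ip{y+z,b-Aw^*}+g\le g .
\end{equation}

Finally, $\nabla_zF(y,z)=-s^+$, and $\|\eta A^\top(z'-z)\|_q\le2\alpha$ for $z'\in Z$. Move $z$ a fraction $t$ toward the maximizer in $g$. By (\ref{eq:smooth}), $G$ decreases by at least $tg-Ct^q\alpha^q$, and this cannot exceed $\xi\alpha^q$. With $t=\xi^{1/q}$ we get $g\le C\alpha^q\xi^{1/p}\le1/T$. \qed

\subsection{Proof of Lemma~\ref{lem:refresh}}\label{sec:refresh}

\paragraph{Column masses.}
Let $M_j=\sum_i\Delta m_i|A_{ij}|^q$, so that $\sum_jM_j\le\|\Delta m\|_1$. Make the left query $(\Delta m_i^{1/q}\zeta_i)_i$ with independent symmetric $q$-stable $\zeta_i$. The $j$th answer is distributed as $M_j^{1/q}\zeta_1$. Medians over $O(\log(dT))$ such queries estimate every $M_j$ within a factor $2$, with probability $1-T^{-2}$. Add to $\nu_j$ one eighth of the estimate. This adds at most $\frac14\|\Delta m\|_1$ in total, and maintains $\sum_im_i|A_{ij}|^q\le16\nu_j$.

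\paragraph{The model.}
Below we find a matrix $\tilde A$ and a positive probability vector $\pi$ with
\begin{equation}\label{eq:cert}
\wn{(A-\tilde A)x}{m}^2\le\frac1{8T}\wn{x}{\pi^\sigma}^2\qquad\text{for all }x.
\end{equation}
Add $\mu\pi/2$ to $\nu$. Since $\eta^2\mu^{-\sigma}=T$, we then have $\eta\wn{(A-\tilde A)x}{m}\le\frac12\wn{x}{\nu^\sigma}$. Let $\hat A$ be any matrix that is this close to $\tilde A$ and satisfies the second part of (\ref{eq:model}). One exists, because $A$ qualifies. The triangle inequality gives the first part.

\paragraph{Learning from witnesses.}
Let $J=\lceil C\log^4(ndT)\rceil$ and $\beta^2=1/(128T(J+1))$. A \emph{witness} is a vector $x$ with $\|x\|_p\le1$ whose error $e=(A-\tilde A)x$ has $\wn{e}{m}\ge\beta$. Throughout the run we keep $\tilde A_i=\nabla\psi(\zeta_i)$, where $\psi=\frac12\|\cdot\|_p^2$ and initially $\zeta_i=0$. Given a witness, add $e_ix/(p-1)$ to each $\zeta_i$.

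As $\psi$ is $(p-1)$-smooth in $\ell_p$, the quantity $\psi(\zeta_i)-\ip{A_i,\zeta_i}$ drops by at least $e_i^2/(2p-2)$. It starts at $0$ and never falls below $-1/2$. Hence $\|\tilde A_i\|_q=\|\zeta_i\|_p\le2$, and the $e_i^2$ sum to at most $p-1$ over the run. Since $m$ only grows and $\|m\|_1=O(1)$, there are $O(\beta^{-2})=\tilde O(T)$ witnesses in total. It remains to give a test that uses $\tilde O(1)$ queries and returns a witness or a $\pi$ satisfying (\ref{eq:cert}). A refresh repeats this test until it gets $\pi$.

\paragraph{The test.}
Let $B=\diag(m)^{1/2}(A-\tilde A)$, which has spectral norm $O(1)$, and let $\ell=\lceil C\log(2d)\rceil$. Start with $\pi=\one/d$ and repeat the following $J$ times.
\begin{enumerate}
\item Put $M=\diag(\pi)^{-\sigma/2}B^\top B\diag(\pi)^{-\sigma/2}$. For a fresh Gaussian $g$, compute $\chi=M^\ell g$ and $z=\chi/\|\chi\|_2$. (If $\chi=0$, then $B=0$ almost surely, and any $\pi$ will do.)
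\item Let $z'$ be the restriction of $z$ to $\{j:z_j^2\le\pi_j\}$, and let $x=\diag(\pi)^{-\sigma/2}z'$. Then $\|x\|_p^p=\sum_jz_j'^2(z_j'^2/\pi_j)^{p/2-1}\le1$.
\item If $\|Bx\|_2\ge\beta$, return the witness $x$. Otherwise add $z^2$ to $\pi$.
\end{enumerate}
If no witness is found, return $\pi/(J+1)$. This satisfies (\ref{eq:cert}) provided the final $M$ has $\|M\|\le16\beta^2$.

Each update replaces $M$ by $SMS$ with $S$ diagonal and $0\le S\le I$, so $\|M\|$ never grows. The Lieb--Thirring inequality \cite{LT76}, $\tr(SMS)^{r}\le\tr(S^rM^rS^r)$ for $r\ge1$, gives
\begin{equation}\label{eq:LT}
\tr(SMS)^{2\ell}\le\tr(S^2M^{2\ell})\le\tr M^{2\ell}.
\end{equation}
Call a repetition \emph{good} if
\[
\|\chi\|_2^2\ge\tfrac12\tr M^{2\ell},\qquad\|g\|_2^2\le Cd,\qquad\chi_j^2\le C\log(2d)(M^{2\ell})_{jj}\ \text{ for all }j.
\]
By the Paley--Zygmund inequality and Gaussian tail bounds, this has conditional probability at least $1/24$.

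In a good repetition, the eigenvalues below $\|M\|/2$ carry at most $4^{-\ell}Cd\|M\|^{2\ell}\le\|\chi\|_2^2/2$ of $\|\chi\|_2^2$. So $\|M^{1/2}z\|_2\ge\frac12\|M\|^{1/2}$. Suppose that $\|M\|>16\beta^2$ and no witness is found. Then $\|M^{1/2}z'\|_2<\frac14\|M\|^{1/2}$, whence $\|z-z'\|_2\ge\frac14$. The coordinates with $z_j^2>\pi_j$ thus carry a fraction $c/\log(2d)$ of $\tr M^{2\ell}$, and on them $S_{jj}^2\le2^{-\sigma}$. By (\ref{eq:LT}), the trace shrinks by a factor $1-c/\log(2d)$.

The trace starts below $d(Cd)^{2\ell}$, and exceeds $(16\beta^2)^{2\ell}$ while $\|M\|>16\beta^2$. So this can happen only $O(\log^3(ndT))$ times. The test therefore fails with probability $e^{-cJ}$, which allows a union bound over all tests. \qed

\subsection{Proof of Lemma~\ref{lem:select}}

Fix a step. Let $y^0$ minimize $F(\cdot,0)$, and put $\theta^0=\hat\theta(y^0,0)$ and $x^0=\nabla\Psi_\nu(\theta^0)$. Define
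\[
\Phi(u)=\sum_j\phi_j(u_j)=\Psi_\nu(\theta^0+u)-\Psi_\nu(\theta^0)-\ip{x^0,u},\qquad
h(\Delta)=\ip{\nabla_yF(y^0,0),\Delta}+\tfrac12\wn{\Delta}{1/m}^2,
\]
where $\Delta$ ranges over $0\le y^0+\Delta\le m$. By optimality of $y^0$, we have $h(\Delta)\ge\frac12\wn{\Delta}{1/m}^2$. Expanding $F$ gives
\[
G(z)=G(0)+\ip{\eta Ax^0-s-\eta b,z}+W(\eta A^\top z),\qquad
W(v):=\min_\Delta\big\{\Phi(v+\eta\hat A^\top\Delta)+h(\Delta)\big\}.
\]
The function $W$ is known to the algorithm, and one query gives $Ax^0$. Only the argument $v=\eta A^\top z$ is unknown, and $\|v\|_q\le\alpha$. The next lemma, proved in Section~\ref{sec:sketch}, evaluates $W$ from a sketch of $v$.

\begin{lemma}\label{lem:sketch}
Let $\delta\in(0,1/2)$. There is a random matrix $S$ with $O((\Upsilon/\delta)^{C}\log(2d))$ rows, whose law does not depend on the state of the algorithm, with the following property. For any fixed state satisfying (\ref{eq:model}) and any fixed $v$ with $\|v\|_q\le\alpha$, the value $W(v)$ can be estimated within $\delta\alpha^q$ from $Sv$, with probability at least $3/4$.
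\end{lemma}

The difficulty is that the state must be independent of $S$. We therefore define a selection rule that makes no reference to the sketch, and use the sketch only to find what that rule selects.

\paragraph{Sparse candidates.}
Let $Z_K$ be the set of averages of $K$ vertices of $Z$, so $|Z_K|\le(n+1)^K$. Let $z^\circ$ minimize $G$ over $Z$, and let $z$ be the average of $K$ independent random vertices with mean $z^\circ$. Apply (\ref{eq:smooth}), and then, in each coordinate, the inequality $\E|\sum X_l|^q\le2\sum\E|X_l|^q$ for independent centered variables. This gives
\[
\E G(z)\le G(z^\circ)+C\,\E\|\eta A^\top(z-z^\circ)\|_q^q\le G(z^\circ)+C\alpha^qK^{1-q}.
\]
So for some $K=\Gamma^{O(1)}$, the set $Z_K$ contains a point within $\xi\alpha^q/2$ of the minimum.

\paragraph{The rule.}
Let $\Lambda=C(K\log(n+1)+\log T)$ and $\tau=\xi\alpha^q/(2\Lambda)$. In each step draw fresh standard exponentials $e_z$ for $z\in Z_K$, and select the minimizer $z^\dagger$ of $G(z)-\tau e_z$. With probability $0.99$, all exponentials in $O(T)$ steps are at most $\Lambda$, and then every $z^\dagger$ is a valid selection. Call the run that follows this rule the \emph{ideal run}.

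Call $z$ a \emph{contender} if $G(z)-\tau e_z$ is within $4\tau$ of the minimum. Given the other exponentials, there is a threshold $t$ such that $z=z^\dagger$ when $e_z>t$, and $z$ is a contender only when $e_z\ge t-4$. Thus $\Pr(z\text{ is a contender})\le e^4\Pr(z=z^\dagger)$. So each step has at most $e^4$ contenders in expectation. With probability $0.99$, the ideal run has $O(T)$ contenders in total.

\paragraph{Finding $z^\dagger$.}
Before the first step, draw $O(\Lambda)$ independent copies of $S$ with $\delta=\xi/(2\Lambda)$, and compute $AS^\top$ for each. This costs $\tilde O(\Gamma^{C_p})$ queries, and yields $S\eta A^\top z$ for every $z$. The ideal run is independent of these copies. Taking medians, with probability $0.99$ we obtain estimates $\tilde G$ with $|\tilde G-G|\le\tau$ on all of $Z_K$, in every step of the ideal run.

In each step, the actual algorithm lists those $z$ for which $\tilde G(z)-\tau e_z$ is within $2\tau$ of its minimum. This list contains $z^\dagger$ and consists of contenders. For each listed $z$, the algorithm queries $A^\top z$ and computes $G(z)$ exactly, which identifies $z^\dagger$. By induction the actual run coincides with the ideal one. \qed

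\subsection{Proof of Lemma~\ref{lem:sketch}}\label{sec:sketch}

Write $w=\eta\hat A^\top\Delta$. The functions $\phi_j\ge0$ obey (\ref{eq:smooth}) and (\ref{eq:self}). Comparing with $\Delta=0$, the minimizer in $W(v)$ has $\Phi(v+w)+h(\Delta)\le C\alpha^q$. By convexity and (\ref{eq:self}),
\[
\Phi(w)\le\Phi(v+w)-\ip{\nabla\Phi(w),v}\le C\alpha^q+C\alpha\,\Phi(w)^{1/p},
\]
so $\Phi(w)\le C\alpha^q$ as well. We may thus minimize over the known set $\mathcal D$ of those $\Delta$ with $h(\Delta)\le C\alpha^q$ and $\Phi(w)\le C\alpha^q$. It suffices to estimate, uniformly over $\mathcal D$, the sum
\[
\sum_jg_j(w_j),\qquad g_j(t):=\phi_j(v_j+t)-\phi_j(t).
\]

On $\mathcal D$ we have $|\Delta|\le m$, so $\sum_im_i|\Delta_i/m_i|^p\le2h(\Delta)\le C\alpha^q$. H\"older's inequality then gives, for every $u\in\R^d$,
\begin{equation}\label{eq:holder}
|\ip{w,u}|\le C\Upsilon\Big(\sum_im_i|(\hat Au)_i|^q\Big)^{1/q}.
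\end{equation}
In particular $|w_j|\le C\Upsilon\nu_j^{1/q}$, by (\ref{eq:model}). We use parameters $Q_0,N\ge1$ and $\kappa<1/2$, fixed at the end.

\paragraph{Dropping columns.}
Draw $Q$ uniformly from $[Q_0,2Q_0]$, and let $J=\{j:\nu_j\le Q|v_j|^q\}$. Since $2-q\sigma=q$, we have $\sum_{j\notin J}\nu_j^{-\sigma}v_j^2\le Q^{-\sigma}\alpha^q$. Also $|g_j(w_j)|\le|v_j\phi_j'(w_j)|+\frac12\nu_j^{-\sigma}v_j^2$. By Cauchy--Schwarz and (\ref{eq:self}),
\begin{equation}\label{eq:err1}
\sum_{j\notin J}|g_j(w_j)|\le CQ_0^{-\sigma/2}\alpha^q .
\end{equation}

\paragraph{Sampling columns.}
Draw independent uniform $U_j\in[0,1]$. Let $P_j=\min\{1,N|v_j/\alpha|^q\}$ and $\mathcal S=\{j:U_j\le P_j\}$. Consider the estimate
\[
\Xi(w)=\sum_{j\in J\cap\mathcal S}g_j(w_j)/P_j .
\]
Only the set $J'=\{j\in J:P_j<1\}$ contributes to its error. The function $g_j$ is $C|v_j|^{q-1}$-Lipschitz, and $0\le g_j(0)\le C|v_j|^q$. With independent signs $\varepsilon_j$, put $u_j=\varepsilon_j|v_j|^{q-1}/P_j$ for $j\in J'\cap\mathcal S$, and $u_j=0$ otherwise. Symmetrization and the contraction principle \cite[Theorem 4.12]{LT91} give
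\[
\E\sup_{\mathcal D}\Big|\Xi(w)-\sum_{j\in J}g_j(w_j)\Big|\le C\,\E\sup_{\mathcal D}|\ip{w,u}|+C\alpha^qN^{-1/2},
\]
where the last term accounts for the values $g_j(0)$. The $u_j$ are independent and symmetric, and $q\le2$. So by (\ref{eq:model}),
\[
\E\sum_im_i|(\hat Au)_i|^q\le16\sum_{j\in J'}\nu_j\E|u_j|^q=16\Big(\frac{\alpha^q}N\Big)^{q-1}\sum_{j\in J'}\nu_j\le16Q\alpha^q\Big(\frac{\alpha^q}N\Big)^{q-1}.
\]
By (\ref{eq:holder}) and Markov's inequality, with probability $0.99$ the sampling error on $\mathcal D$ is at most
\begin{equation}\label{eq:err2}
C\Upsilon Q_0^{1/q}N^{-1/p}\alpha^q .
\end{equation}

\paragraph{Recovering the sample.}
Let $\zeta_j=v_jU_j^{-1/q}$ and $t_0=\alpha N^{-1/q}$, so that $\mathcal S=\{j:|\zeta_j|\ge t_0\}$. For $t>0$,
\[
\Pr(\|\zeta\|_\infty>t\alpha)\le t^{-q},\qquad\E\sum_j\min\{\zeta_j^2,t^2\alpha^2\}\le Ct^{2-q}\alpha^2 .
\]
Hence $\|\zeta\|_2\le C\alpha$ with probability $0.98$. Let $\Sigma$ be a random sign matrix with $k=\lceil C\kappa^{-2}N^{2/q}\log(2d)\rceil$ rows, and take $S=\Sigma\diag(U)^{-1/q}$. By Hoeffding's inequality, with probability $0.99$ the vector $\tilde\zeta=\Sigma^\top Sv/k$ satisfies $\|\tilde\zeta-\zeta\|_\infty\le\kappa t_0$. Then $\tilde v_j=U_j^{1/q}\tilde\zeta_j$ has relative error at most $\kappa$ for every $j\in\mathcal S$.

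The expected number of $j$ with $|\zeta_j|/t_0\in[1-\kappa,1+\kappa]$ is $O(\kappa N)$. As $Q$ is random and $\E|\mathcal S|\le N$, so is the expected number of $j\in\mathcal S$ with $\nu_j/(Q|v_j|^q)=1\pm O(\kappa)$. If $\kappa\le c/N$, then with probability $0.99$ there are no such indices, and $\tilde v$ identifies $J\cap\mathcal S$ exactly.

For $j\in J$ we have $|w_j|\le C\Upsilon Q^{1/q}|v_j|$. So replacing $v_j$ by $\tilde v_j$ in $g_j(w_j)/P_j$ changes this term by at most $C\kappa\Upsilon Q_0|v_j|^q/P_j$. Since $\E\sum_{j\in\mathcal S}|v_j|^q/P_j\le\alpha^q$, with probability $0.99$ the total change is at most
\begin{equation}\label{eq:err3}
C\kappa\Upsilon Q_0\alpha^q .
\end{equation}
Choose $Q_0$, then $N$, then $1/\kappa$, each polynomial in $\Upsilon/\delta$, so that (\ref{eq:err1}), (\ref{eq:err2}) and (\ref{eq:err3}) are each at most $\delta\alpha^q/3$. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}\label{sec:refine}

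Let $\epsilon'$ be the error in Proposition~\ref{prop:feas}, for a matrix with $n+1$ rows. Its output can be checked with one query, so repetition makes its failure probability negligible. Let $f(w)=\|w\|_p^p$. We use the fact \cite{AKPS19} that $f(w+\Delta)-f(w)-\ip{\nabla f(w),\Delta}$ is within constant factors of
\[
B_w(\Delta):=\sum_j\big(|w_j|^{p-2}\Delta_j^2+|\Delta_j|^p\big).
\]

Fix a guess $\gamma\le\gamma_A$, and let $w^*$ be optimal for (\ref{eq:game}). Call $w$ \emph{feasible} if $Aw\ge(\gamma-C_2\epsilon')\one$, for a large constant $C_2$. The proposition with $\omega=0$ and $b=\gamma\one$ gives a feasible $w$ with $f(w)=O(1)$.

Suppose $w$ is such a point and $f(w)-1\ge C_3\epsilon'$, for a large constant $C_3$. Then
\[
\rho^*:=\ip{\nabla f(w),w-w^*}\ge f(w)-1+cB_w(w^*-w),
\]
and $\rho^*=O(1)$. Let $\rho\in[\rho^*/2,\rho^*]$ be a power of two. The vector $\Delta=w^*-w$ satisfies
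\[
A\Delta\ge\gamma\one-Aw,\qquad-\ip{\nabla f(w),\Delta}\ge\rho,\qquad B_w(\Delta)\le C_4\rho .
\]
Substitute $\Delta=(C_4\rho)^{1/p}u$ and $\omega=|w|^p/(C_4\rho)$, so that $B_w(\Delta)=C_4\rho D_\omega(u)$. Append the known row $-\nabla f(w)/\|\nabla f(w)\|_q$ to $A$, and apply the proposition. It returns $\Delta$ such that $w+\Delta$ is feasible, $-\ip{\nabla f(w),\Delta}\ge\rho-C\epsilon'\ge\rho/2$, and $B_w(\Delta)\le C\rho$. For a small constant $t$, the point $w+t\Delta$ is feasible and
\[
f(w+t\Delta)\le f(w)-t\rho/2+Ct^2\rho\le f(w)-c\,(f(w)-1).
\]

We try all $O(\log(1/\epsilon'))$ possible values of $\rho$, and keep the feasible point with the smallest $f$. After $O(\log(1/\epsilon'))$ such rounds, $f(w)\le1+C_3\epsilon'$. Scaling $w$ into the unit ball gives $\min_i(Aw)_i\ge\gamma-O(\epsilon')$.

This last inequality can be checked with one query, and it holds for every guess $\gamma\le\gamma_A$. So binary search over $\gamma\in[0,1]$ finds an $O(\epsilon')$-suboptimal point, with $\tilde O(T)$ queries in total. Choosing $T$ to make this error at most $\epsilon$ completes the proof. \qed

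\section{Discussion}

The lower bound of \cite{KS} holds for randomized algorithms for every $p$, and its exponent can be raised for every $p>4$. Together with \cite{KOS26,WF}, the randomized complexity is now known up to logarithms at $p=1,2,\infty$. For $2<p<\infty$, randomized algorithms are polynomially more efficient than deterministic ones, so no resisting oracle argument can determine their complexity.

The main open problem is the exact exponent for $2<p<\infty$. Our constant $c_p$ is small, and we did not optimize it. On the other side, our construction pays a factor $T^{1/p}$ because each key must be longer than the sketch it hides from. For $2<p\le4$ it gives nothing beyond $\epsilon^{-2/3}$. Finally, Theorem~\ref{thm:upper} concerns queries only. Its selection step searches a superpolynomial set of candidates, and we do not know whether the speedup can be achieved in polynomial time.

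\end{document}
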